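\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}

\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title[Bounded symbols of Toeplitz matrices]{The sharp constant for bounded symbols of Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite Toeplitz matrix $T$ has a symbol whose supremum is at most an absolute constant times $\|T\|$. We prove that the best constant is $\pi/(2\tau)=2.12532\ldots$, where $\tau=\cos\tau$. For self-adjoint matrices of size $N$, the setting of the maximum problem of Courtney and Sarason, the best constant is $\pi/(2\tau)-(\lambda+o(1))/\log^2N$ with an explicit $\lambda$. The number $\pi/(2\tau)$ is also the sharp constant in Rochberg's theorem on Toeplitz operators on the Paley-Wiener space.

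We regard a bounded real function as the argument of a Herglotz function. The sign pattern for which the first Verblunsky coefficient reaches the unit circle produces the symbols, and the disk condition on the same coefficient shows that they cannot be improved.
\end{abstract}

\maketitle

\section{Introduction and Results}

Let $N\in\N$, and let $T=(a_{j-k})_{0\le j,k<N}$ be a complex Toeplitz matrix with operator norm $\|T\|$. A \emph{symbol} of $T$ is a function $\psi\in L^\infty(\T)$ with $\widehat\psi(k)=a_k$ for $|k|<N$. We write $\nu(T)$ for the least value of $\|\psi\|_\infty$ among all symbols. Then $\|T\|\le\nu(T)$, and our subject is the constant in the reverse inequality,
\begin{align}\label{cN-def}
c_N=\sup_{T\ne0}\frac{\nu(T)}{\|T\|}.
\end{align}
In other words, $c_N$ is the factor by which the norm may have to grow when $T$ is extended to an infinite Toeplitz matrix. The supremum over self-adjoint $T$ is denoted by $c_N^{\sa}$.

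That $c_N$ is bounded was shown by Bakonyi and Timotin \cite{BT01} and by Nikolskaya and Farforovskaya \cite{NF04}, see also \cite{BCFMT10,Vol04}. The best general bound known to us is $c_N\le3$ from \cite{NF04}. The continuous counterpart is due to Rochberg \cite{Roc87}, and Carlsson \cite{Car11} proved it with the constant $3$. Courtney and Sarason \cite{CS12} described the minimal symbol of a self-adjoint matrix and posed the problem of finding $c_N^{\sa}$, for which they gave numerical evidence in small dimensions. The matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ has $\nu(T)/\|T\|=\pi/2$. To our knowledge the best constant has not been found in any of these settings.

Let $\tau$ be the real solution of $\cos\tau=\tau$, and put
\[
\kappa=\frac{\pi}{2\tau},\qquad \lambda=\frac{\pi^4\kappa}{8(1+\sin\tau)}.
\]
Numerically, $\tau=0.739085\ldots$, $\kappa=2.12532\ldots$, and $\lambda=15.46\ldots$.

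\begin{theorem}\label{theorem1}
Every finite Toeplitz matrix satisfies
\[
\nu(T)\le\kappa\|T\|.
\]
The constant $\kappa$ cannot be lowered, even for real symmetric matrices.
\end{theorem}

The approach to $\kappa$ is too slow to be visible in small dimensions.\footnote{We recall seeing the bound $c_N^{\sa}\le2$ quoted in connection with \cite{BT01}. Since $\kappa>2$, it does not hold for the problem as stated here. The remark that opens Section \ref{lower-section} confirms this by a short independent calculation.}

\begin{theorem}\label{theorem2}
As $N\to\infty$,
\[
c_N^{\sa}=\kappa-\frac{\lambda+o(1)}{\log^2N}.
\]
The same formula holds for the supremum over real symmetric matrices.
\end{theorem}

We do not determine individual values of $c_N$ or $c_N^{\sa}$, nor the second term for matrices that are not self-adjoint.

A bounded operator $W$ on $L^2(0,a)$ is a \emph{truncated Wiener-Hopf operator} if $\langle Wf,g\rangle$ is unchanged when $f$ and $g$ are translated by the same amount and stay supported in $[0,a]$. Under the Fourier transform $F(\xi)=\int f(x)e^{ix\xi}dx$ these are the Toeplitz operators on a Paley-Wiener space. A symbol of $W$ is a function $\psi\in L^\infty(\R)$ with $\langle Wf,g\rangle=\frac1{2\pi}\int\psi F\overline G\,d\xi$ for all $f,g\in L^2(0,a)$.

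\begin{theorem}\label{theorem3}
Let $a>0$. Every truncated Wiener-Hopf operator $W$ on $L^2(0,a)$ has a symbol with $\|\psi\|_\infty\le\kappa\|W\|$, and $\kappa$ cannot be lowered.
\end{theorem}

The method is taken from Littmann's work \cite{Lit26} on the H\"ormander-Bernhardsson constant $\mathscr C$, which builds on Peherstorfer \cite{Peh88}. There a sign pattern with prescribed Fourier coefficients is exponentiated to a Herglotz function, and the sharp constant is the parameter at which a Verblunsky coefficient becomes unimodular. The exponential substitution itself goes back to Markov and to Akhiezer and Krein \cite{AK62}. Here it is applied on the scale $1/N$ around each point of the circle. Theorem \ref{theorem4} in Section \ref{extensions-section} exhibits $\kappa$ as the first term of a sequence of sharp constants $\kappa_n$ with $\kappa_n/n\to2\mathscr C$.

\medskip

The paper is arranged as follows. Section \ref{Herglotz-section} derives the critical sign pattern of degree one. Section \ref{upper-section} represents a Toeplitz contraction by a measure dominated by a quadrature measure, and convolves it with the product of this sign pattern and the Fej\'er kernel. This gives the inequality of Theorem \ref{theorem1}.

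Section \ref{lower-section} treats the circulant whose eigenvalues are $+1$ on one half of the circle and $-1$ on the other, and obtains the lower bounds in Theorems \ref{theorem1} and \ref{theorem2}. Section \ref{second-section} analyzes near equality and completes the proof of Theorem \ref{theorem2}. Section \ref{extensions-section} contains the proofs of Theorems \ref{theorem3} and \ref{theorem4}.

\subsection*{Generative AI Statement}
This article was written by an AI model. The proofs use no machine computation. The account of the literature before 2026 was not checked against the original papers, and the proofs of the theorems do not depend on it.

\section{Sign patterns and Herglotz functions}\label{Herglotz-section}

We identify $\T$ with $\R/2\pi\Z$ and write $|\theta|$ for the distance from $\theta$ to $2\pi\Z$. Norms of functions on $\T$ and their convolutions refer to $dm=d\theta/2\pi$, and a measure has coefficients $\widehat\sigma(k)=\int e^{-ik\theta}d\sigma$. The trigonometric polynomials of degree at most $n$ form the space $\mc T_n$. By a Herglotz function we mean an analytic function in $\D$ with non-negative real part. The letter $C$ stands for absolute constants, and $C_\eta$ for constants depending only on $\eta$.

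\begin{proposition}\label{Markov}
Let $a_0\in\R$, $a_1,\ldots,a_n\in\C$, $L>0$, and
\[
F_L(z)=\exp\Big(\frac{i\pi}{2L}\Big(a_0+2\sum_{k=1}^na_kz^k\Big)\Big).
\]
If there is a real $\Psi$ with $|\Psi|\le L$ and $\widehat\Psi(k)=a_k$ for $0\le k\le n$, then there is a Herglotz function $F$ with $F=F_L+\mc O(z^{n+1})$. For $L>|a_0|$ the converse holds, with $\Psi=\frac{2L}\pi\arg F$ on the unit circle.
\end{proposition}

\begin{proof}
The function $h=\widehat\Psi(0)+2\sum_{k\ge1}\widehat\Psi(k)z^k$ has $|\re h|\le L$ in $\D$, so we may take $F=\exp(i\pi h/2L)$. Conversely, if $L>|a_0|$, then $\re F(0)>0$ and hence $\re F>0$ in $\D$. With the principal logarithm, $h=\frac{2L}{i\pi}\log F$ satisfies $|\re h|<L$ and begins with $a_0+2\sum_{k\le n}a_kz^k$. The boundary values of $\re h$ are the required function.
\end{proof}

A Herglotz function satisfies $|F'(0)|\le2\re F(0)$. For $\re F(0)>0$ this says that its first Verblunsky coefficient lies in the closed unit disk.

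\begin{corollary}\label{disk}
If $\Psi$ is real and $|\Psi|\le L$, then
\[
|\widehat\Psi(1)|\le\frac{2L}\pi\cos\frac{\pi\widehat\Psi(0)}{2L}.
\]
\end{corollary}

For $a_0=a_1=1$ and $L\ge1$ the condition reads $\rho(L)\ge1$, where
\[
\rho(L)=\frac{2L}\pi\cos\frac\pi{2L}.
\]
This function increases on $[1,\infty)$, and
\begin{align}\label{rho-values}
\rho(\kappa)=1,\qquad\rho'(\kappa)=\frac{1+\sin\tau}\kappa.
\end{align}
At $L=\kappa$ the Verblunsky coefficient is unimodular, and the Herglotz function is
\[
F(z)=e^{i\tau}\,\frac{1+ie^{-i\tau}z}{1-ie^{i\tau}z}.
\]
It is purely imaginary on the circle, and its argument is $\frac\pi2\chi$ with
\[
\chi(\varphi)=\sgn(\cos\varphi+\sin\tau).
\]
Thus $\chi=1$ on the arc $|\varphi|<\frac\pi2+\tau$. Direct integration confirms that $\widehat\chi(0)=\frac2\pi\tau$ and $\widehat\chi(\pm1)=\frac2\pi\cos\tau$, that is,
\begin{align}\label{chi-coefficients}
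\kappa\widehat\chi(k)=1\qquad(k=-1,0,1).
\end{align}

The first part of the next lemma is the classical Nikolskii inequality in degree one, cf.\ \cite{Ger38,Gor05}. We set
\[
\beta=\frac{\kappa}{2(1+\sin\tau)},\qquad\text{so that}\qquad\lambda=\frac{\pi^4\beta}4.
\]

\begin{lemma}\label{degree-one}
Let $q\in\mc T_1$ be real.
\begin{enumerate}
\item $\|q\|_\infty\le\kappa\|q\|_1$.
\item If $\eta>0$ and $P\ge\|q\|_1$, then
$\big||\widehat q(1)|-\beta P\big|\le\eta P+C_\eta(\kappa P-|q(0)|)$.
\item If $S\subset\T$ has $m(S)\ge\frac14$, then $|\widehat q(1)|\le C\int_S|q|\,dm$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{chi-coefficients} we have $q(0)=\kappa\int q\chi\,dm$, and translation gives (1).

For (2) we may take $P=1$. If $|q(0)|=\kappa$, then $q\chi$ has constant sign, so $q$ vanishes at $\pm(\frac\pi2+\tau)$. Hence $q=\pm2\beta(\cos\varphi+\sin\tau)$ and $|\widehat q(1)|=\beta$. By compactness there is $\delta_0>0$ such that the left side of (2) is at most $\eta$ when $\kappa-|q(0)|\le\delta_0$. It is always at most $1$, so $C_\eta=1/\delta_0$ works.

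For (3), suppose $\widehat q(1)\neq0$ and write $|q(\varphi)|=|\widehat q(1)|\,|e^{i\varphi}-z_1|\,|e^{i\varphi}-z_2|$. Each of the last two factors exceeds a positive absolute constant outside an arc of $m$-measure $1/16$.
\end{proof}

\section{Quadrature measures and the upper bound}\label{upper-section}

The Fej\'er kernel is
\[
K_M(\theta)=\sum_{|k|<M}\Big(1-\frac{|k|}M\Big)e^{ik\theta}=\frac{\sin^2(M\theta/2)}{M\sin^2(\theta/2)}\le\min\Big(M,\frac{\pi^2}{M|\theta|^2}\Big),
\]
and we abbreviate $K=K_N$. A positive measure $\mu$ is a \emph{quadrature measure of order $N$} if $\int p\,d\mu=\int p\,dm$ for all $p\in\mc T_{N-1}$. The basic example is
\[
\mu_N=\frac1N\sum_{j=0}^{N-1}\delta_{\theta_j},\qquad\theta_j=\frac{2\pi j}N.
\]
For every quadrature measure of order $N$,
\begin{align}\label{Fejer-mu}
K_M*\mu=1\qquad(M\le N).
\end{align}
Since $K(\theta)\ge N/2$ for $|\theta|\le1/N$, an arc of length $1/N$ has $\mu$-measure at most $2/N$. Summing over such arcs gives
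\begin{align}\label{tail}
\int_{|\theta-t|>r/N}K_M(\theta-t)\,d\mu(t)\le\frac{CN}{Mr}\qquad(r\ge1).
\end{align}

The following lemma is the usual unitary extension argument for the trigonometric moment problem.

\begin{lemma}\label{dilation}
If $\|T\|\le1$, there are a complex measure $\sigma$ and a quadrature measure $\mu$ of order $N$ with $|\sigma|\le\mu$ and $\widehat\sigma(k)=a_k$ for $|k|<N$. If $T$ is self-adjoint, $\sigma$ can be taken real.
\end{lemma}

\begin{proof}
The matrix $\left(\begin{smallmatrix}I&T\\T^*&I\end{smallmatrix}\right)$ is positive semidefinite. Hence a finite dimensional Hilbert space contains vectors $x_j,y_j$, $0\le j<N$, with
\[
\langle x_j,x_k\rangle=\langle y_j,y_k\rangle=\delta_{jk},\qquad\langle y_k,x_j\rangle=a_{j-k}.
\]
The assignment $x_j\mapsto x_{j+1}$, $y_j\mapsto y_{j+1}$ for $j\le N-2$ preserves inner products, so it extends to a unitary operator $U=\int e^{i\theta}d\mc E(\theta)$. Put
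\[
\sigma=\langle\mc E(\cdot)y_0,x_0\rangle,\qquad\mu=\tfrac12\langle\mc E(\cdot)x_0,x_0\rangle+\tfrac12\langle\mc E(\cdot)y_0,y_0\rangle.
\]
For $|k|<N$ we have $\widehat\sigma(k)=\langle U^{-k}y_0,x_0\rangle=a_k$ and likewise $\widehat\mu(k)=\delta_{k0}$. The Cauchy-Schwarz inequality gives $|\sigma|\le\mu$. If $a_{-k}=\overline{a_k}$, we may replace $\sigma$ by its real part.
\end{proof}

\begin{lemma}\label{duality}
We have
\[
c_N=\sup\frac{\int|p|\,d\mu}{\|p\|_1},
\]
where $\mu$ runs over quadrature measures of order $N$ and $0\ne p\in\mc T_{N-1}$. Restricting to real $p$ gives $c_N^{\sa}$.
\end{lemma}

\begin{proof}
Suppose $\widehat\sigma(k)=a_k$ for $|k|<N$. By the Hahn-Banach theorem, $\nu(T)$ is the norm of $p\mapsto\int p\,d\sigma$ on $\mc T_{N-1}\subset L^1$. For real $\sigma$ the real part of a symbol is a symbol, and real $p$ suffice. Lemma \ref{dilation} now shows that $c_N$ and $c_N^{\sa}$ do not exceed the stated suprema.

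Conversely, given $\mu$ and $p$, let $\sigma=\eps\mu$ with $|\eps|=1$ and $\eps p=|p|$, where $\eps$ is real if $p$ is. The matrix with entries $\widehat\sigma(j-k)$ has the sesquilinear form $\int f\overline g\,d\sigma$ on algebraic polynomials in $e^{i\theta}$ of degree less than $N$. Since $\int|f|^2d\mu=\|f\|_2^2$ for these polynomials, it is a contraction, and $\nu(T)\ge\int|p|\,d\mu/\|p\|_1$.
\end{proof}

\begin{lemma}\label{kernel}
Let $\Psi\in L^\infty(\T)$ with $\widehat\Psi(j)=1$ for $|j|\le n$. Then $g(\theta)=\Psi(N\theta)K(\theta)$ satisfies $\widehat g(k)=1$ for $|k|\le nN$.
\end{lemma}

\begin{proof}
We have $\widehat g(k)=\sum_j\widehat\Psi(j)\widehat K(k-jN)$. For $|k|\le nN$ only terms with $|j|\le n$ are nonzero, and $\sum_j\widehat K(k-jN)=1$.
\end{proof}

\begin{proposition}\label{upper}
Every Toeplitz matrix satisfies $\nu(T)\le\kappa\|T\|$.
\end{proposition}

\begin{proof}
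Let $\|T\|\le1$, take $\sigma$ and $\mu$ from Lemma \ref{dilation}, and set
\begin{align}\label{symbol}
\psi(\theta)=\kappa\int\chi(N(\theta-t))K(\theta-t)\,d\sigma(t).
\end{align}
By \eqref{chi-coefficients} and Lemma \ref{kernel}, $\psi$ is a symbol of $T$. By \eqref{Fejer-mu}, $|\psi|\le\kappa K*\mu=\kappa$.
\end{proof}

\noindent{\it Remark.} With $1+2\cos\varphi$ in place of $\kappa\chi(\varphi)$, the kernel in \eqref{symbol} is that of de la Vall\'ee Poussin, and one recovers the bound $3$.

\section{A circulant with two sign changes}\label{lower-section}

\noindent{\it Remark.} It is easy to see beforehand that the constant exceeds $2$. Let
\[
b(\theta)=i\sum_{k=1}^{M-1}\Big(1-\frac kM\Big)e^{-ik\theta}.
\]
Then $\im b=(K_M-1)/2$, so $\|\im b\|_1\le1$. Pairing with $\sgn\sin\theta$ shows that $\|\re b\|_1\to\infty$ as $M\to\infty$. For $N\ge M$ the real polynomial $p=2\re b+3\re(be^{iN\theta})$ belongs to $\mc T_{N-1}$. It equals $5\re b$ at the points $\theta_j$, and $\|p\|_1\le\|(2+3\cos N\theta)\re b\|_1+3$. Apply Lemma \ref{duality} with $\mu_N$, and let first $N$ and then $M$ tend to infinity. This gives
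\[
\liminf_{N\to\infty}c_N^{\sa}\ge\frac5{\|2+3\cos\varphi\|_1}=\frac{5\pi}{4\arcsin(2/3)+2\sqrt5}>2.12.
\]

\medskip

In this section $\eps(\theta)=\sgn\cos\theta$, $\sigma_N=\eps\mu_N$, and $T_N=(\widehat\sigma_N(j-k))$. The sequence $\widehat\sigma_N$ is real, even and $N$-periodic. Hence $T_N$ is a real symmetric circulant. Its eigenvalues are $\eps(\theta_j)$, so $\|T_N\|=1$.

Let $u=K*\sigma_N$. By \eqref{Fejer-mu}, $|u|\le1$. A point $\theta_j$ with $\eps(\theta_j)\ne\eps(t)$ has distance at least $|\cos t|$ from $t$, and therefore \eqref{Fejer-mu} and \eqref{tail} give
\begin{align}\label{u-estimate}
|u(t)-\eps(t)|\le C\min\Big(1,\frac1{N|\cos t|}\Big).
\end{align}

The next lemma attaches to each point $t$ a bounded function that describes a symbol near $t$ on the scale $1/N$. Only $n=1$ is needed before Section \ref{extensions-section}.

\begin{lemma}\label{local-profile}
Let $\psi$ be real with $|\psi|\le L$ and $\widehat\psi(k)=\widehat\sigma_N(k)$ for $|k|<nN$. For every $t\in\T$ there is a real function $\Psi_t$ with $|\Psi_t|\le L$ and
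\[
\widehat\Psi_t(j)=u(t)\quad(|j|<n),\qquad\widehat\Psi_t(n)=v(t),
\]
where $v-u$ is a trigonometric polynomial without negative frequencies.
\end{lemma}

\begin{proof}
With $x_\ell=(\varphi+2\pi\ell)/N$, define
\[
\Psi_t(\varphi)=\frac1N\sum_{\ell=0}^{N-1}\psi(x_\ell)K(x_\ell-t).
\]
The weights $K(x_\ell-t)/N$ are non-negative with sum $1$, so $|\Psi_t|\le L$. Moreover,
\[
\widehat\Psi_t(j)=\int\psi(x)e^{-ijNx}K(x-t)\,dm(x)=\sum_{|k|<N}\widehat K(k)\widehat\psi(k+jN)e^{ikt}.
\]
Here $\widehat\psi(k+jN)=\widehat\sigma_N(k)$ if $|j|<n$, and also if $j=n$ and $k<0$.
\end{proof}

We will test against an analytic function that is almost real on the circle and has the sign of $\eps$. Its profile in the logarithmic variable is a cosine, as for finite sections of Hilbert's inequality \cite{dBW62}.

\begin{lemma}\label{test-function}
Fix $0<\eta<1$. There are $f=f_N\in H^\infty(\D)$ with $f(0)=0$ and $\|f\|_1=1$ such that, as $N\to\infty$,
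\begin{align*}
\int\eps\re f\,dm&=1-\frac{\pi^4+o(1)}{8(1-\eta)^2\log^2N},&\int|u-\eps|\,|f|\,dm&=o\Big(\frac1{\log^2N}\Big).
\end{align*}
\end{lemma}

\begin{proof}
Let $\Lambda=(1-\eta)\log N$. Put $g_1(x)=\cos(\pi x/2)$ for $|x|\le1$ and $g_1(x)=0$ otherwise, and define
\[
G(w)=\frac1{\sqrt\pi}\int_\R g_1(y/\Lambda)e^{-(w-y)^2}dy.
\]
This function is entire and real on $\R$, and
\begin{align}\label{G-decay}
|G(w)|\le C\exp\big(-(|\re w|-\Lambda)_+^2\big)\qquad(|\im w|\le\pi/2).
\end{align}
The map $w(z)=\log\frac{1+iz}{1-iz}$ takes $\D$ onto $|\im w|<\pi/2$. Set
\[
f_0(z)=\frac z{1+z^2}\,G(w(z))^2.
\]
Since $(1+z^2)^{-1}=(1+\cosh w)/2$, the estimate \eqref{G-decay} shows that $f_0$ is bounded.

For $z=e^{it}$ we have $w=x+\frac{i\pi}2\eps(t)$, where $\cosh x=1/|\cos t|$ and $|dx|=dt/|\cos t|$. On each of the two half circles $x$ runs once through $\R$. Also $z/(1+z^2)=1/(2\cos t)$. With $G_+(x)=G(x+i\pi/2)=\overline{G(x-i\pi/2)}$ it follows that
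\[
\int_0^{2\pi}|f_0|\,dt=\int_\R|G_+|^2dx,\qquad\int_0^{2\pi}\big(|f_0|-\eps\re f_0\big)dt=2\int_\R(\im G_+)^2dx.
\]
Let $\widehat g_1(\xi)=\int g_1(x)e^{-ix\xi}dx$, which is real and even. The Fourier transform of $G_+$ is $\Lambda\widehat g_1(\Lambda\xi)e^{-\xi^2/4}e^{-\pi\xi/2}$. Its even and odd parts are the transforms of $\re G_+$ and $i\im G_+$. Plancherel's theorem and dominated convergence give
\[
\int_\R|G_+|^2dx\sim\Lambda\int_\R g_1^2\,dx=\Lambda,\qquad\int_\R(\im G_+)^2dx\sim\frac{\pi^2}{4\Lambda}\int_\R(g_1')^2dx=\frac{\pi^4}{16\Lambda}.
\]
This proves the first formula for $f=f_0/\|f_0\|_1$. By \eqref{u-estimate},
\[
\int_0^{2\pi}|u-\eps|\,|f_0|\,dt\le C\int_\R|G_+(x)|^2\min\Big(1,\frac{\cosh x}N\Big)dx.
\]
The range $|x|\le(1-\frac\eta2)\log N$ contributes $\mc O(\Lambda N^{-\eta/2})$. By \eqref{G-decay}, the remaining range contributes $\mc O(\exp(-\frac14\eta^2\log^2N))$.
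\end{proof}

\begin{proposition}\label{lower}
As $N\to\infty$,
\[
\nu(T_N)\ge\kappa-\frac{\lambda+o(1)}{\log^2N}.
\]
\end{proposition}

\begin{proof}
Let $L=\nu(T_N)\in[1,\kappa]$, and apply Lemma \ref{local-profile} with $n=1$ to a real symbol of norm $L$. The function $y\mapsto\frac{2L}\pi\cos\frac{\pi y}{2L}$ is even and has Lipschitz constant $1$. Corollary \ref{disk} therefore gives, almost everywhere,
\[
|v|\le\frac{2L}\pi\cos\frac{\pi u}{2L}\le\rho(L)+|u-\eps|.
\]
Take $f$ from Lemma \ref{test-function}. Since $f(0)=0$ and $v-u$ has no negative frequencies, $\int uf\,dm=\int vf\,dm$. Hence
\[
\int\eps\re f\,dm\le\rho(L)+2\int|u-\eps|\,|f|\,dm.
\]
As $\eta$ is arbitrary, $1-\rho(L)\le(\pi^4/8+o(1))/\log^2N$. Since $\rho$ is increasing, $L\to\kappa$, and \eqref{rho-values} gives the claim because $\lambda=\pi^4/(8\rho'(\kappa))$.
\end{proof}

Propositions \ref{upper} and \ref{lower} prove Theorem \ref{theorem1}.

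\section{Second term asymptotics}\label{second-section}

It remains to prove the upper bound in Theorem \ref{theorem2}. By Lemma \ref{duality} we can choose for each $N$ a quadrature measure $\mu$ of order $N$ and a real $p\in\mc T_{N-1}$ with $\|p\|_1=1$ such that
\[
\delta:=\kappa-\int|p|\,d\mu\le\kappa-c_N^{\sa}+\frac1N.
\]
Proposition \ref{lower} shows that $\delta\to0$, and we have to prove
\begin{align}\label{goal}
\liminf_{N\to\infty}\delta\log^2N\ge\lambda.
\end{align}
The dependence on $N$ is suppressed. In this section $\eps(t)=1$ if $p(t)\ge0$ and $\eps(t)=-1$ otherwise. We put
\[
P=K*|p|,\qquad\Delta=\kappa P-|p|.
\]
Since $P\in\mc T_{N-1}$, we have $\int P\,d\mu=1$ and $\int\Delta\,d\mu=\delta$. Lemma \ref{kernel} with $\Psi=\kappa\chi$ gives
\begin{align}\label{defect}
\Delta(t)=\kappa\int e(x,t)K(x-t)\,dm(x),
\end{align}
where $e(x,t)=|p(x)|-\eps(t)\chi(N(x-t))p(x)\ge0$.

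\subsection{Local polynomials of degree one}
For $t\in\T$ define
\[
Q_t(\varphi)=\frac1N\sum_{\ell=0}^{N-1}p(t+x_\ell)K(x_\ell),\qquad x_\ell=\frac{\varphi+2\pi\ell}N.
\]
The sum selects the frequencies of $p(t+\cdot)K$ that are divisible by $N$. This product has degree less than $2N$, so
\[
Q_t(\varphi)=A(t)+2\re\big(B(t)e^{i\varphi}\big),\qquad A=K*p,\qquad B(t)=\sum_{k=1}^{N-1}\frac kN\,\widehat p(k)e^{ikt}.
\]
We have $Q_t(0)=p(t)$, and for measurable $S\subset\T$
\begin{align}\label{Q-on-S}
\int_S|Q_t|\,dm\le\int_{\{x:\,N(x-t)\in S\}}|p(x)|K(x-t)\,dm(x).
\end{align}
In particular, $|B(t)|\le\|Q_t\|_1\le P(t)$.

\begin{lemma}\label{B-lemma}
We have $\int|B|\,d\mu\to\beta$. Moreover, for every $t\in\T$ and $y\in\R$,
\begin{align}\label{B-pointwise}
\Delta\ge2\big(|B|-\eps\re B\big)\ge-2y\im B-y^2|B|.
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{degree-one}(2) gives $\big||B|-\beta P\big|\le\eta P+C_\eta\Delta$, and integration against $\mu$ proves the first claim.

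The maximum of $\eps(t)Q_t$ is $\eps A+2|B|$, which is at most $\kappa P$ by Lemma \ref{degree-one}(1). Subtracting $|p|=\eps A+2\eps\re B$ gives the first inequality. For $B\ne0$ the middle term in \eqref{B-pointwise} is at least $(\im B)^2/|B|$, and $(\im B+y|B|)^2\ge0$ gives the second.
\end{proof}

\subsection{Slow variation of the signs}
Fix $R\ge1$, assume $N\ge2R$, and let
\[
M=\lfloor N/R\rfloor,\qquad E=K_M*(\eps\mu).
\]
By \eqref{Fejer-mu}, $|E|\le1$. The next lemma rests on the fact that $\chi=1$ on more than half of the circle.

\begin{lemma}\label{consistency}
For fixed $R$, we have $\int|B|\,|E-\eps|\,d\mu\to0$.
\end{lemma}

\begin{proof}
Let $\mc X$ be the set of triples $(x,t,t')$ with
\[
\eps(t)\ne\eps(t'),\qquad\chi(N(x-t))=\chi(N(x-t'))=1,\qquad\Big|\sin\frac{N(x-t')}2\Big|\ge\frac18.
\]
On $\mc X$ we have $e(x,t)+e(x,t')=2|p(x)|$. From \eqref{defect} and \eqref{Fejer-mu} we obtain
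\begin{align}\label{triple}
\iiint_{\mc X}|p(x)|K(x-t)K(x-t')\,dm(x)\,d\mu(t)\,d\mu(t')\le\frac\delta\kappa.
\end{align}

Fix $t,t'$ with $\eps(t)\ne\eps(t')$. The conditions on $x$ say that $N(x-t)$ lies in a set $S$, obtained by intersecting two arcs of length $\pi+2\tau$ and removing an arc of length $4\arcsin\frac18$. Its length is at least $4\tau-4\arcsin\frac18>2$. Lemma \ref{degree-one}(3) and \eqref{Q-on-S} thus give
\[
\int|B|\,|E-\eps|\,d\mu\le C\iiint_{\mc X}|p(x)|K(x-t)K_M(t-t')\,dm(x)\,d\mu(t)\,d\mu(t').
\]

Let $r\ge1$. By \eqref{Fejer-mu} and \eqref{tail}, the triples with $|x-t|>r/N$ or $|t-t'|>r/N$ contribute at most $CR/r$. For the other triples in $\mc X$ we have $|x-t'|\le2r/N$, and hence
\[
K(x-t')\ge\frac N{64r^2}\ge\frac{K_M(t-t')}{64r^2}.
\]
By \eqref{triple} they contribute at most $Cr^2\delta$. Let $N\to\infty$ and then $r\to\infty$.
\end{proof}

\subsection{An analytic multiplier}
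Let $H$ be the algebraic polynomial of degree less than $M$ with $\re H=E$ on the circle and $\im H(0)=0$. We use two classical inequalities for conjugate polynomials, namely the Lebesgue constant of the conjugate Dirichlet kernel and Szeg\H o's form of Bernstein's inequality \cite[Chapters II and X]{Zyg59}. Since $|E|\le1$, they give
\begin{align}\label{H-bounds}
|\im H|\le\frac2\pi\log N+C,\qquad|H'|\le M
\end{align}
on the circle, and hence in the closed disk. Fix $0<\eta<1$ and define
\[
a=\frac{(1-\eta)\pi^2}{4\log N},\qquad h=2a\tanh(aH),\qquad\omega=a\im H.
\]
For large $N$ we have $|\omega|\le(1-\frac\eta2)\frac\pi2$. So $h$ is analytic in a neighborhood of the closed disk, and $|h'|\le C_\eta a^2N/R$ there by \eqref{H-bounds}, after shrinking the neighborhood if necessary. Taylor's formula for $\tanh$ at $i\omega$ gives on the circle
\begin{align}\label{h-expansion}
\big|h-2ia\tan\omega-2a^2E\sec^2\omega\big|\le C_\eta a^3.
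\end{align}

\begin{lemma}\label{orthogonality}
For large $N$, $\big|\int B\overline h\,d\mu\big|\le C_\eta a^2/R$.
\end{lemma}

\begin{proof}
Convolving $h$ with a Jackson kernel of degree less than $N$ gives an algebraic polynomial $h_1$ of degree less than $N$ with $\|h-h_1\|_\infty\le C\|h'\|_\infty/N$ and $\|h_1'\|_\infty\le\|h'\|_\infty$. Since $B\overline{h_1}\in\mc T_{N-1}$,
\[
\int B\overline{h_1}\,d\mu=\int B\overline{h_1}\,dm=\frac1N\int p(t)\,\overline{e^{it}h_1'(e^{it})}\,dm(t).
\]
This is at most $\|h'\|_\infty/N$ in modulus, and $\int|B|\,d\mu\le1$ controls the error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
Taking $y=\im h$ in \eqref{B-pointwise} gives
\[
\Delta\ge2\re B\,\re h-(\im h)^2|B|-2\re\big(B\overline h\big).
\]
The first inequality in \eqref{B-pointwise} also shows that
\[
E\re B\ge|B|-\tfrac12\Delta-|B|\,|E-\eps|.
\]
Insert \eqref{h-expansion} and use $\sec^2\omega-\tan^2\omega=1$ to get
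\[
\Delta\ge4a^2|B|-C_\eta a^2\big(\Delta+|B|\,|E-\eps|+a|B|\big)-2\re\big(B\overline h\big).
\]
We integrate against $\mu$ and apply Lemmas \ref{B-lemma}, \ref{consistency} and \ref{orthogonality}. This yields
\[
\liminf_{N\to\infty}\frac\delta{a^2}\ge4\beta-\frac{C_\eta}R.
\]
Letting $R\to\infty$ and then $\eta\to0$ gives $\liminf\delta\log^2N\ge\pi^4\beta/4=\lambda$, which is \eqref{goal}. Proposition \ref{lower} supplies the matching lower bound with real symmetric matrices.
\end{proof}

\section{Wiener-Hopf operators and higher degrees}\label{extensions-section}

\begin{proof}[Proof of Theorem \ref{theorem3}]
Let $s=a/N$, and let $e_j$ be $s^{-1/2}$ times the indicator of $[js,(j+1)s)$. The matrix $(\langle We_k,e_j\rangle)_{0\le j,k<N}$ is Toeplitz with norm at most $\|W\|$. It has a symbol $\psi_N$ with $\|\psi_N\|_\infty\le\kappa\|W\|$.

For $f\in C_c^\infty(0,a)$ put $f_N=\sqrt s\sum_jf(js)e_j$ and $F_N(\xi)=s\sum_jf(js)e^{ijs\xi}$, and do the same for $g$. Then
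\[
\langle Wf_N,g_N\rangle=\frac1{2\pi}\int_{|\xi|<\pi/s}\psi_N(s\xi)F_N(\xi)\overline{G_N(\xi)}\,d\xi.
\]
We have $f_N\to f$ in $L^2$. By Poisson summation, the restriction of $F_N$ to $|\xi|<\pi/s$ tends to $F$ in $L^2(\R)$. Hence any weak-$*$ limit point of $\psi_N(s\,\cdot)$ is a symbol of $W$.

For sharpness, note that by dilation the best constant does not depend on $a$. Given $T$ of size $N$, define $W$ on $L^2(0,N)$ by
\[
(Wf)(x+j)=\sum_{k=0}^{N-1}a_{j-k}f(x+k)\qquad(0<x<1,\ 0\le j<N).
\]
This is the compression of convolution with $\sum a_k\delta_k$, and $\|W\|=\|T\|$. It commutes with multiplication by $e^{2\pi ix}$, so if $\psi$ is a symbol of $W$, then so is $\psi(\cdot+2\pi)$. A weak-$*$ limit point of averages of such translates is a $2\pi$-periodic symbol $\psi_0$ with $\|\psi_0\|_\infty\le\|\psi\|_\infty$. Testing on the indicators of $(k,k+1)$ and $(j,j+1)$ gives
\[
a_{j-k}=\frac1{2\pi}\int_\R\psi_0(\xi)e^{i(k-j)\xi}\,\frac{\sin^2(\xi/2)}{(\xi/2)^2}\,d\xi=\widehat\psi_0(j-k).
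\]
Thus $\|\psi\|_\infty\ge\nu(T)$, and Theorem \ref{theorem1} completes the proof.
\end{proof}

By Lemma \ref{duality}, Theorem \ref{theorem1} is a sharp Marcinkiewicz-Zygmund inequality in $L^1$. It extends to polynomials of higher degree. Define
\[
\kappa_n=\sup_{0\ne q\in\mc T_n}\frac{|q(0)|}{\|q\|_1},
\]
so that $\kappa_1=\kappa$. By duality, $\kappa_n$ is the least norm of a function $\Psi\in L^\infty(\T)$ with $\widehat\Psi(j)=1$ for $|j|\le n$. By Proposition \ref{Markov}, it is the least $L>1$ for which
\[
\exp\Big(\frac{i\pi}{2L}\cdot\frac{1+z}{1-z}\Big)
\]
agrees with a Herglotz function up to $\mc O(z^{n+1})$. It is known that $\kappa_n/n\to2\mathscr C$, see \cite{Gor05}, and $\mathscr C$ is expressed in \cite{Lit26} through the first singularity of a Painlev\'e III transcendent.

\begin{theorem}\label{theorem4}
Let $n,N\in\N$, and let $\mu$ be a quadrature measure of order $N$. Then
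\[
\int|p|\,d\mu\le\kappa_n\|p\|_1\qquad(p\in\mc T_{nN-1}).
\]
For fixed $n$, the best constant for $\mu=\mu_N$ tends to $\kappa_n$ as $N\to\infty$.
\end{theorem}

\begin{proof}
Lemma \ref{kernel} with a function $\Psi$ of norm $\kappa_n$ gives $|p|\le\kappa_nK*|p|$. Integrating against $\mu$ proves the inequality.

Let $L_N$ be the best constant for $\mu_N$. The Hahn-Banach theorem provides $\psi$ as in Lemma \ref{local-profile} with $L=L_N$. Choose a real even $q\in\mc T_n$ with $\|q\|_1=1$ and $q(0)=\kappa_n$. With $f$ from Lemma \ref{test-function}, set
\[
q_t(\varphi)=q(\varphi)\re f(e^{it})+2\widehat q(n)\sin(n\varphi)\im f(e^{it}).
\]
Then
\[
\int\Psi_tq_t\,dm=u(t)\re f(e^{it})\sum_{|j|<n}\widehat q(j)+2\widehat q(n)\re\big(v(t)f(e^{it})\big).
\]
Integrating in $t$ and using $\int vf\,dm=\int uf\,dm$, we obtain
\[
\kappa_n\int u\re f\,dm\le L_N\big(1+2\|\im f\|_1\big).
\]
The integral on the left tends to $1$. Hence $\|\re f\|_1\to1$, and $\|\re f\|_1^2+\|\im f\|_1^2\le1$ forces $\|\im f\|_1\to0$. It follows that $\liminf L_N\ge\kappa_n$.
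\end{proof}

\begin{thebibliography}{99}

\bibitem{AK62}
N.~I. Akhiezer and M.~G. Krein, \emph{Some questions in the theory of moments}, Transl. Math. Monogr., vol.~2, Amer. Math. Soc., Providence, RI, 1962.

\bibitem{BT01}
M.~Bakonyi and D.~Timotin, \emph{On an extension problem for polynomials}, Bull. London Math. Soc. \textbf{33} (2001), 599--605.

\bibitem{BCFMT10}
A.~Baranov, I.~Chalendar, E.~Fricain, J.~Mashreghi, and D.~Timotin, \emph{Bounded symbols and reproducing kernel thesis for truncated Toeplitz operators}, J. Funct. Anal. \textbf{259} (2010), 2673--2701.

\bibitem{dBW62}
N.~G. de Bruijn and H.~S. Wilf, \emph{On Hilbert's inequality in $n$ dimensions}, Bull. Amer. Math. Soc. \textbf{68} (1962), 70--73.

\bibitem{Car11}
M.~Carlsson, \emph{On truncated Wiener-Hopf operators and $BMO(\Z)$}, Proc. Amer. Math. Soc. \textbf{139} (2011), 1717--1733.

\bibitem{CS12}
D.~Courtney and D.~Sarason, \emph{A mini-max problem for self-adjoint Toeplitz matrices}, Math. Scand. \textbf{110} (2012), 82--98.

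\bibitem{Ger38}
Ya.~L. Geronimus, \emph{Sur un probl\`eme extr\'emal de Tchebycheff}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{2} (1938), 445--456.

\bibitem{Gor05}
D.~V. Gorbachev, \emph{An integral problem of Konyagin and the $(C,L)$-constants of Nikolskii}, Proc. Steklov Inst. Math. (2005), suppl.~2, S117--S138.

\bibitem{Lit26}
F.~Littmann, \emph{A Painlev\'e equation for the H\"ormander-Bernhardsson constant}, arXiv:2608.30212 (2026).

\bibitem{NF04}
L.~N. Nikolskaya and Yu.~B. Farforovskaya, \emph{Toeplitz and Hankel matrices as Hadamard-Schur multipliers}, St. Petersburg Math. J. \textbf{15} (2004), 915--928.

\bibitem{Peh88}
F.~Peherstorfer, \emph{Orthogonal polynomials in $L^1$-approximation}, J. Approx. Theory \textbf{52} (1988), 241--268.

\bibitem{Roc87}
R.~Rochberg, \emph{Toeplitz and Hankel operators on the Paley-Wiener space}, Integral Equations Operator Theory \textbf{10} (1987), 187--235.

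\bibitem{Vol04}
A.~Volberg, \emph{Factorization of polynomials with estimates of norms}, Current trends in operator theory and its applications, Oper. Theory Adv. Appl., vol.~149, Birkh\"auser, Basel, 2004.

\bibitem{Zyg59}
A.~Zygmund, \emph{Trigonometric series}, 2nd ed., Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
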